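\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent{\bf Proof}: }
\newcommand{\qed}{\hfill{\bf q.e.d.}\medskip}
\title{\bf Singular Riemannian Foliations of Spheres\\ with Small Leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an irreducible singular Riemannian foliation of $S^{n-1}$ with leaves of dimension less than $n/9$ is the orbit foliation of a group of isometries. More generally, every singular Riemannian foliation of a round sphere with leaves of dimension at most $d$ is composed of a linear group action and a foliation of a subspace of dimension at most $9d$. The proof rests on a homogeneity criterion which is sharp for the Hopf fibration of $S^{15}$. As a consequence we obtain a universal lower bound for the diameter of the leaf space in this range.
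\end{abstract}

\section{Introduction}

Gromoll and Grove \cite{GG} proved that the Riemannian foliations of round spheres with leaves of dimension at most three are homogeneous, that is, given by the orbits of a group of isometries. The Hopf fibration of $S^{15}$ shows that this fails in dimension seven. Ranjan \cite{Ra} proved that it is the only substantial Riemannian submersion of $S^{15}$ with connected 7-dimensional fibres. Wilking \cite{W} removed the hypothesis of substantiality, and Lytchak and Wilking \cite{LW} completed the classification of regular foliations. The last two papers depend on the topology of sphere fibrations.

Much less is known when leaves of different dimensions are allowed, although such foliations of spheres are the local models for all singular Riemannian foliations. There are inhomogeneous examples in codimension one \cite{FKM} and in arbitrarily large codimension \cite{R2}. The general homogeneity theorems in the literature are that of Thorbergsson \cite{T}, for irreducible polar foliations of codimension at least two in the sphere, and that of Radeschi \cite{R1}, for leaves of dimension at most three. In the examples of \cite{FKM} and \cite{R2} the leaves take up a large part of the dimension of the sphere. This suggests the following question:

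{\it Is a singular Riemannian foliation of a round sphere homogeneous as soon as its leaves, of whatever dimension, are small compared with the sphere?}

We extend the foliation by dilations to the ambient Euclidean space $V$, and write $\dim\F$ for the largest dimension of a leaf. Leaves are connected, but need not be closed. A subspace of $V$ is {\it saturated} if it is a union of leaves, and $\F$ is {\it irreducible} if there is none besides $0$ and $V$. An inhomogeneous foliation can be multiplied by a large trivial factor, and the product can then be composed with a group action. Our main theorem says that this is the only way in which the answer can be negative.

\begin{theorem}\label{main}
Let $\F$ be a singular Riemannian foliation of the unit sphere of $V$. There are an orthogonal splitting $V=V_0\oplus V_1$ into saturated subspaces, a singular Riemannian foliation $\F_1$ of $V_1$, with $\{0\}$ as a leaf, such that
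$$\dim V_1\le 9\dim\F_1\le 9\dim \F,$$
and a connected Lie subgroup $G\subset SO(V_0)\times SO(V_1)$ permuting the leaves of $\F_1$, such that the leaves of $\F$ are the sets
$$G\cdot(\{w\}\times L),\qquad w\in V_0,\quad L \mbox{ a leaf of }\F_1 .$$
\end{theorem}

For each $d$, the search for inhomogeneous foliations of dimension $d$ is thus reduced to spheres of dimension less than $9d$.

\begin{corollary}\label{irr}
A singular Riemannian foliation $\F$ of $S^{n-1}$ is homogeneous unless it has a nonzero saturated subspace of dimension at most $9\dim\F$. In particular, an irreducible $\F$ with $n>9\dim\F$ is homogeneous.
\end{corollary}

The group is produced by the following criterion. The {\it strata} are the components of the sets on which the leaves have constant dimension, and a stratum is {\it singular} if that dimension is not the largest one. For $\dim\F>0$ the stratum through the origin is singular.

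\begin{theorem}\label{crit}
Let $d=\dim\F$. Suppose that every singular stratum $\Sigma\subset V$, with leaves of dimension $d_\Sigma$, satisfies
\begin{equation}\label{star}
{\rm codim}\,\Sigma>2(d-d_\Sigma)+2 .
\end{equation}
Then $\F$ is the orbit foliation of a connected Lie subgroup of $SO(V)$ of dimension $d$.
\end{theorem}

For a regular foliation of $S^{n-1}$ the condition reads $n>2d+2$, and in this range we recover homogeneity without any topological classification. The Hopf fibration of $S^{15}$ has $n=2d+2$, and no nonzero Killing field is tangent to its fibres \cite{GWZ}. So the inequality (\ref{star}) cannot be made weak, and the constant $9$ in Theorem \ref{main} cannot be lowered below $16/7$. We do not claim that $9$ is optimal. An application to the diameter of the leaf space is given in the last section.

\noindent{\bf Acknowledgement:} Building Killing fields from the differentials of basic fields is the plan of \cite{GG}. Our horizontal 3-spaces play the part that rank three plays in \cite{T}. The extension argument of Section 4 is modelled on Horrocks' splitting criterion and its version for reflexive sheaves \cite{AY}, and the choice of stratum in Section 6 imitates the Harder--Narasimhan filtration. The Jordan algebra of basic quadratic forms was introduced by Mendes and Radeschi \cite{MR}, and composed foliations by Radeschi \cite{R2}.

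\section{Slices and Basic Fields}

In this section we fix notation and record the general facts that will be used. From now on a {\it foliation} of a Euclidean space $V$ is a singular Riemannian foliation having $\{0\}$ as a leaf. Such a foliation is invariant under dilations. We put $n=\dim V$ and $d=\dim\F$.

For $p\in V$, the tangent and normal spaces of the leaf $L_p$ are denoted by $\V_p$ and $\nu_p$. Both are regarded as linear subspaces of $V$, so that $p\in\nu_p$. We put $d(p)=\dim\V_p$, and call $p$ {\it regular} if $d(p)=d$. The regular set is open, dense and connected, and the strata are submanifolds (\cite{Mo}, Chapter 6; \cite{LT}, Section 2). A vector field is {\it vertical} if it is tangent to the leaves. A function is {\it basic} if it is constant on them. If $u\in\nu_p$, then the span of $p$ and $u$ is normal to the leaves at each of its points.

\noindent{\bf (F1) Slices} (\cite{Mo}, Chapter 6; \cite{LT}, Section 2). For each $e\in V$ there is a foliation $\F_e$ of $\nu_e$ with the following property. There are balls $P\subset L_e$ about $e$ and $B\subset\nu_e$ about $0$, and a diffeomorphism of $P\times B$ onto a neighbourhood of $e$, which sends $(e,u)$ to $e+u$ and carries $P\times\F_e$ to $\F$. The point leaves of $\F_e$ form a subspace $H_e$, and $\F_e$ is the product of the points of $H_e$ with a foliation of $N_e=\nu_e\cap H_e^\perp$. The stratum $\Sigma_e$ through $e$ has tangent space $\V_e\oplus H_e$ and normal space $N_e$. In particular $\F$ itself splits off the subspace $H_0$ of its point leaves.

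\noindent{\bf (F2) Equifocality} (\cite{AT}; \cite{LT}, Section 4). Let $x$ be regular and $T=\V_x$. Each $y\in\nu_x$ extends to a basic normal field along a plaque through $x$. We regard this field as a map of the plaque into $V$, and denote its differential at $x$ by $\Phi_y:T\to V$. The map sends the plaque into the leaf $L_y$, and $\Phi_y(T)=\V_y$.

The position field is basic, so $\Phi_x$ is the inclusion. The map $\Phi_y$ is linear in $y$, and it is injective exactly when the point $y$ is regular. We write
$$\Phi_y=s_y+\omega_y,\qquad s_y:T\to T,\quad \omega_y:T\to\nu_x .$$
Here $s_y$ is symmetric, being a shape operator up to sign. Also $s_x=1$ and $\omega_x=0$.

\noindent{\bf (F3)} A smooth vector field $X$ which is vertical on a dense set is vertical. Indeed, it is vertical on the regular set by continuity. For $u$ in a dense subset of $\nu_p$ the points $p+\tau u$ are regular for small $\tau>0$, and hence $\ip{X(p)}{u}=0$. It follows that two foliations with the same tangent spaces on a dense open set are equal.

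Finally, let $U$ be a saturated subspace. Then $\F|U$ is a foliation, whose dimension we denote by $d(U)$. Lines perpendicular to $U$ are normal to the leaves, so the distance to $U$ is basic. Thus $U^\perp$ is saturated, and so are sums of saturated subspaces. The orthogonal projection onto $U$ is the gradient of a basic function, and by (F2) it maps the tangent spaces of regular leaves onto tangent spaces of leaves. Applying this inside $U+U'$ gives
\begin{equation}\label{sub}
d(U+U')\le d(U)+d(U').
\end{equation}

\section{The Regular Planes}

Throughout this section $d\ge1$ and (\ref{star}) holds. In particular $n\ge 2d+3$. A {\it regular plane} is a 2-dimensional subspace $\ell={\rm span}(x,y)$, with $y\in\nu_x$, all of whose nonzero points are regular. Let $V^\circ$ be the set of nonzero points lying on a regular plane.

\begin{lemma}\label{conn}
$V^\circ$ is open, dense and connected. For $x\in V^\circ$, the $y\in\nu_x$ which span a regular plane with $x$ form an open set.
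\end{lemma}

\pf The pairs $(x,y)$ with $x$ regular and $y\in\nu_x\setminus\R x$ form a connected manifold of dimension $2n-d$. Those which span a regular plane form an open subset. If the span contains a nonzero point of a singular stratum $\Sigma$, then $y=\pm e+cx$ with $e\in\Sigma$, $x\in\nu_e$ and $c\in\R$. Such pairs lie in the smooth image of a manifold of dimension $\dim\Sigma+n-d_\Sigma+1$, which is at most $2n-d-2$ by (\ref{star}). The remaining pairs therefore form a dense connected set, and $V^\circ$ is its projection. \qed

\begin{lemma}\label{control}
Let ${\rm span}(x,y)$ be a regular plane, $k\in T$ and $j\in\{1,2\}$. If $\omega_y(1+\tau s_y)^{-j}k=0$ for all small $\tau\neq0$, then $k=0$. Moreover, for every $\epsilon>0$ the spaces $\V_{x+\tau y}$, $|\tau|<\epsilon$, have zero intersection.
\end{lemma}

\pf The functions $(1+\tau\lambda)^{-j}$ are linearly independent for distinct $\lambda$. So $\omega_y$ kills the component $k_\lambda$ of $k$ in each eigenspace of $s_y$. Then $\Phi_{y-\lambda x}k_\lambda=0$, and $k_\lambda=0$ because $y-\lambda x$ is regular. A vector $k$ in the intersection lies in $T$ and equals $\Phi_{x+\tau y}(1+\tau s_y)^{-1}k$, so the case $j=1$ applies to it. \qed

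\begin{lemma}\label{const}
Let $\psi$ be a smooth map from $V^\circ$ to a manifold, with $d\psi(\nu_x)=0$ for all $x$. Then $\psi$ is constant.
\end{lemma}

\pf We show that $d\psi=0$. This is local, so we may take $\psi$ real valued. Let ${\rm span}(x,y)$ be regular, $k=\nabla\psi(x)\in T$, and $z=x+\tau y$ with $\tau\ne 0$ small. The vector $\nabla\psi(z)$ is vertical, so it equals $\Phi_z\eta$ for some $\eta\in T$. It is orthogonal to $\nu_x$, since $\psi$ is constant on $\nu_x$ near $x$. Thus $\omega_y\eta=0$.

At each point of the plaque through $x$, the function $\psi$ takes the same value as at the image of that point under the basic field $z$. Differentiating gives $\ip{\Phi_z\eta}{\Phi_z\xi}=\ip{k}{\xi}$ for all $\xi\in T$, that is, $(1+\tau s_y)^2\eta=k$. By Lemma \ref{control}, $k=0$. \qed

We now complexify. For $x\in V^\circ$ put $E=\nu_x\otimes\C$, and let $\Delta\subset E$ be the algebraic cone on which $\Phi_z:T\otimes\C\to V\otimes\C$ is not injective. The next lemma is the reason for the number $2d+2$.

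\begin{lemma}\label{flat}
Each regular plane $\ell$ through $x$ lies in a 3-dimensional subspace $\Pi\subset\nu_x$ such that every point of $\Delta\cap(\Pi\otimes\C)$ is a complex multiple of a real vector. The cone $\Delta$ has codimension at least two.
\end{lemma}

\pf Let $\ell={\rm span}(x,y)$. The space $\nu_x\cap\nu_y$ contains $\ell$ and has dimension at least $n-2d\ge3$. Choose $\Pi$ between the two.

For $a,b\in\nu_x$, extended as basic fields, consider the 1-form $\alpha=\ip{da}{b}$ on the plaque through $x$. It is skew in $a,b$, and up to sign it is dual to the O'Neill field $A_ab$. By O'Neill's curvature formula its length is constant along the plaque. If $a,b\in\Pi$, then $\alpha$ vanishes at $x$ by the choice of $\Pi$, and hence identically. The equation $d\alpha=0$ says that $\ip{\Phi_a\xi}{\Phi_b\eta}$ is symmetric in $\xi,\eta$. Therefore, with Hermitian norms,
$$|\Phi_{a+ib}\,\xi|^2=|\Phi_a\xi|^2+|\Phi_b\xi|^2,\qquad a,b\in\Pi,\quad \xi\in T\otimes\C .$$
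So if $a+ib\in\Delta$, every point of ${\rm span}(a,b)$ is singular. Two planes in $\Pi$ have a common line and $\ell$ is regular, so $a$ and $b$ are linearly dependent. It follows in particular that $\Delta$ meets $\ell\otimes\C$ only at $0$, which gives the codimension. \qed

\section{The Group of the Foliation}

In this section we prove Theorem \ref{crit}, by induction on $n$. We may assume that $d\ge1$ and, after splitting off $H_0$, that $d(e)>0$ for all $e\neq0$. By (F1) the slices inherit (\ref{star}). Thus for each $e\ne0$ the foliation $\F_e$ is given by a Lie algebra $\g_e\subset\mathfrak{so}(\nu_e)$ of dimension $d-d(e)$.

If two vertical fields agree at a regular point $z$, the difference of their derivatives at $z$ maps $V$ into $\V_z$. We say that $Z\in{\rm End}(V)$ {\it osculates} $\F$ at $z$ if $Zz\in\V_z$ and $Z-DX(z)$ maps $V$ into $\V_z$ for one, hence every, vertical field $X$ with $X(z)=Zz$.

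\begin{theorem}\label{osc}
Let $x\in V^\circ$ and $\xi\in T$. There is a unique $Z_\xi\in{\rm End}(V)$ which satisfies $Z_\xi z=\Phi_z\xi$ for all $z\in\nu_x$ and osculates $\F$ at every $z\in\nu_x$ with $\det s_z\neq0$.
\end{theorem}

\pf Uniqueness follows from Lemma \ref{control}. For existence, put $\delta(z)=\det s_z$.

{\it Step 1: a rational solution.} Choose coordinates $t\in T$ on the plaque through $x$, and let $z(t)$ be the basic extension of $z\in\nu_x$. The map $(t,z)\mapsto z(t)$ has differential $(\eta,u)\mapsto\Phi_z\eta+u$ at $(0,z)$, so it is a local diffeomorphism there if $\delta(z)\ne0$. By (F2) it then carries the constant field $\xi$ to a vertical field near $z$, with value $\Phi_z\xi$ at $z$. The derivative $R_\xi(z)\in{\rm End}(V)$ of this field at $z$ is determined by
\begin{equation}\label{R}
R_\xi(z)u=\Phi_u\xi\quad(u\in\nu_x),\qquad
R_\xi(z)\Phi_z\eta=\partial_\eta\partial_\xi z(0)\quad(\eta\in T).
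\end{equation}
Hence $R_\xi(z)$ is linear in $\xi$, it is rational and homogeneous of degree zero in $z$, and $\delta R_\xi$ is a polynomial.

Let $Q$ be the cokernel of the map $\Phi:T\otimes\mathcal O_E\to V\otimes\mathcal O_E$ of algebraic sheaves on $E$. It is locally free outside $\Delta$. By Lemma \ref{flat} the maximal minors of $\Phi$, which are the components of $\Lambda^d\Phi$, have no common factor in any local ring of $E$ or in its completion. These rings are factorial. By Cramer's rule, a vector with entries in one of them lies in the image of $\Phi$ as soon as its wedge product with $\Lambda^d\Phi$ vanishes. In particular $Q$ and its completed stalks are torsion free.

Fix $u\in V$, and let $\sigma$ be the rational section of $Q$ defined by $R_\xi u$.

{\it Step 2: $\sigma$ is regular at every real point $e\in\nu_x\setminus\{0\}$.} In the product neighbourhood (F1) of $e$, take the coordinate fields of $P$ together with a basis of $\g_e$. This gives $d$ smooth vertical fields $X_1,\dots,X_d$. Restrict them to $\nu_x$, and let $\hat X_i$ be their Taylor series at $e$. We have $X_i\wedge\Lambda^d\Phi=0$ by (F2). So $\hat X_i=\Phi M_i$, where the $M_i$ are the columns of a $d\times d$ matrix $M$ of formal power series.

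We claim that $M$ is invertible. The line $e+\tau x$ lies in both $\nu_x$ and $\nu_e$. Its points are regular for small $\tau\ne0$, because $\delta(e+\tau x)=\det(s_e+\tau)$. Hence $x$ is a regular point of $\F_e$, and the vectors obtained by applying a basis of $\g_e$ to $x$ are independent. It follows that $X_1\wedge\dots\wedge X_d$ vanishes along this line to order exactly $d-d(e)$ at $\tau=0$. On the other hand $\Phi_e$ has rank $d(e)$, so $\Lambda^d\Phi$ vanishes to at least this order. Since $\hat X_1\wedge\dots\wedge\hat X_d=\det M\cdot\Lambda^d\Phi$, the claim follows.

At real points $z$ near $e$ with $\delta(z)\neq0$ we may write $X_i(z)=\Phi_zm_i(z)$. The function $\delta m_i$ extends smoothly over a neighbourhood of $e$ and has Taylor series $\delta M_i$. Comparing $X_i$ with the field of Step 1 which has the same value at $z$ gives
$$D_uX_i(z)\equiv R_{m_i(z)}(z)\,u\pmod{\V_z}.$$
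Multiply by $\delta^2$, wedge with $\Lambda^d\Phi$, and take Taylor series. We find that the class of $R_{M_i}u$ is that of the Taylor series of $D_uX_i$, and so lies in the completed stalk $\hat Q_e$. As $M$ is invertible, $\sigma\in\hat Q_e$. Completion is faithfully flat, and therefore $\sigma\in Q_e$.

{\it Step 3: $\sigma$ is constant.} Let $Y\subset E$ be the closed cone on which $\sigma$ is not regular. It lies in $\{\delta=0\}$ and has no nonzero real point. Take $\ell\subset\Pi$ as in Lemma \ref{flat}. The zeros of $\delta$ on $\ell\otimes\C$ are multiples of real vectors, because $s_x=1$ and the $s_y$ are symmetric. Thus every irreducible component of $\{\delta=0\}$ has a nonzero real point, and $Y$ has codimension at least two. As $Q$ is locally free outside $\Delta$, Hartogs' theorem gives $Y\subset\Delta$.

By Lemma \ref{flat}, $Y$ now meets $\Pi\otimes\C$ at most in $0$. So $Y$ has codimension at least three, and consequently $H^1(E\setminus Y,\mathcal O)=0$. Hence $\sigma$ lifts to a section of $V\otimes\mathcal O$ over $E\setminus Y$, which is a polynomial map. Since $\sigma$ is homogeneous of degree zero, the constant term of this map is also a lift. Call its real part $Z_\xi u$.

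Doing this for a basis of $V$, we obtain $Z_\xi\in{\rm End}(V)$ with $Z_\xi\equiv R_\xi(z)$ modulo $\V_z$ at all real $z$ with $\delta(z)\ne0$. For $u\in\nu_x$, equation (\ref{R}) and Lemma \ref{control} give $Z_\xi u=\Phi_u\xi$. So $Z_\xi$ osculates $\F$ at these points. \qed

\noindent{\bf Proof of Theorem \ref{crit}}: For $x\in V^\circ$ let $\g(x)=\{Z_\xi:\xi\in\V_x\}$. It has dimension $d$, since $Z_\xi x=\xi$. It depends smoothly on $x$: by Lemma \ref{control}, $Z_\xi$ is the unique solution of the linear conditions $Z\equiv R_\xi(z)$ modulo $\V_z$ at finitely many points $z$ of a regular plane through $x$.

Let $z$ be a point near $x$ on such a plane $\ell$. The basic field $z$ maps the plaque of $x$ diffeomorphically onto that of $z$, and its inverse is the basic extension of $x\in\nu_z$. Therefore $Z_\xi\in\g(x)$ and the element of $\g(z)$ with value $\Phi_z\xi$ at $z$ agree on $\ell$. Both osculate $\F$ at the points of $\ell$ near $z$, so they are equal by Lemma \ref{control}. Thus $\g(z)=\g(x)$. By Lemma \ref{conn} the derivative of $\g(\cdot)$ vanishes on an open subset of $\nu_x$, hence on all of it. By Lemma \ref{const}, $\g(x)$ is a fixed space $\g$. Its elements are vertical on $V^\circ$, and so everywhere by (F3).

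Let $\mathfrak h\supset\g$ be the Lie algebra of all linear vertical fields. It lies in $\mathfrak{so}(V)$, since the leaves lie in spheres. If $Z\in\mathfrak h$ vanishes at $x\in V^\circ$, its flow fixes $x$ and acts trivially on the local leaf space, so $Z$ vanishes on $\nu_x$. As $Z$ osculates $\F$, Lemma \ref{control} gives $Z=0$. Hence $\mathfrak h=\g$. The orbits of the corresponding connected group have the same tangent spaces as $\F$ on $V^\circ$, and by (F3) they are the leaves. \qed

\section{The Second Fundamental Form of a Stratum}

We return to an arbitrary foliation. In this section we show that a stratum has large relative nullity when the leaves of its slice are large. Recall that the relative nullity is the kernel of the vector valued second fundamental form $II$.

\begin{theorem}\label{null}
Let $w\in V$ and $t=d(w)$. Suppose that $\dim U\le 9\,d(U)$ for every subspace $U\subset N_w$ which is saturated for $\F_w$. Then the relative nullity of $\Sigma_w$ at $w$ has codimension at most $7t$ in $T_w\Sigma_w$.
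\end{theorem}

Write $H=H_w$, $N=N_w$ and $T=\V_w$. The stratum contains $w+a$ for small $a\in H$, so $II(H,H)=0$. For $a\in H$ define $\varphi_a:N\to T$ by
$$\ip{\varphi_av}{\xi}=\ip{II(a,\xi)}{v}.$$
Those $a$ with $\varphi_a=0$ belong to the relative nullity. So we have to show that the space $\mathcal A=\{\varphi_a:a\in H\}$ has dimension at most $6t$.

\begin{lemma}\label{quad}
For $a\in H$, the quadratic form $|\varphi_av|^2$ on $N$ is basic for $\F_w$.
\end{lemma}

\pf Let $v\in N$ be regular for $\F_w$, and let $p=w+\tau v$ with $\tau>0$ small. When $v$ moves in its leaf, each point $p+ca$, with $c$ small, moves in a leaf of $\F$. So the projection of $a$ to the local leaf space at $p$ does not change. Hence the length of the vertical part of $a$ at $p$ is locally constant as $v$ moves in its leaf.

Choose vertical fields $X_1,\dots,X_t$ whose values $\xi_i$ at $w$ form an orthonormal basis of $T$. The space $\V_p$ is spanned by the $X_i(p)$ and the tangent space of $\F_w$ at $v$. The latter is orthogonal to $a$ and to $T$. For $u\in\nu_w$ we have $\ip{X_i(w+\tau u)}{u}=0$, so the form $\ip{D_uX_i}{u'}$ is skew on $\nu_w$. Since $X_i$ is tangent to the stratum,
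$$\ip{X_i(p)}{a}=-\tau\ip{D_aX_i}{v}+O(\tau^2)=-\tau\ip{\varphi_av}{\xi_i}+O(\tau^2).$$
The squared length of the vertical part of $a$ is therefore $\tau^2|\varphi_av|^2+O(\tau^3)$. Thus $|\varphi_av|^2$ is constant on regular leaves, and by continuity it is basic. \qed

Let $J$ be the space of symmetric operators on $N$ whose quadratic forms are basic. The inner product of the gradients of two basic functions is basic, so $J$ is a Jordan subalgebra of ${\rm Sym}(N)$ containing the identity. We use the classification of such subalgebras (\cite{MR}, proof of the Classification Theorem in Section 3; this part is pure algebra and does not need closed leaves). It says the following.

There are splittings $J=\bigoplus J_i$ and $N=\bigoplus N_i$, the latter orthogonal, such that $J_i$ acts only on $N_i$ and contains the projection onto $N_i$. Each $N_i$ is an orthogonal sum $U_1\oplus\dots\oplus U_m$, and the diagonal blocks of the elements of $J_i$ are scalars. If $m\ge3$, then $N_i$ is the space of $j\times m$ matrices over $\K=\R,\C$ or $\mathbb H$, with columns $U_l=\K^j$, and $J_i$ consists of the right multiplications by Hermitian $m\times m$ matrices.

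\noindent{\bf Proof of Theorem \ref{null}}: By Lemma \ref{quad} and polarization, $\psi^*\varphi+\varphi^*\psi\in J$ for $\varphi,\psi\in\mathcal A$. We note that
\begin{equation}\label{block}
\varphi u=0\quad\Longrightarrow\quad \ip{\psi u}{\varphi v}=\ip{u}{(\psi^*\varphi+\varphi^*\psi)v}\ \mbox{ for all }v\in N .
\end{equation}
Let $\mathcal A_i$ consist of the restrictions to $N_i$ of those elements of $\mathcal A$ which vanish on $N_1,\dots,N_{i-1}$. Let $T_i\subset T$ be the span of their images. Then $\dim\mathcal A=\sum\dim\mathcal A_i$, and the $T_i$ are mutually orthogonal by (\ref{block}). It suffices to show that $\dim\mathcal A_i\le6\dim T_i$.

Fix $i$. Let $\mathcal B_l$ consist of the restrictions to $U_l$ of those elements of $\mathcal A_i$ which vanish on $U_1,\dots,U_{l-1}$. Each element of $\mathcal B_l$ is a multiple of an isometric embedding. So evaluation at a unit vector is injective on $\mathcal B_l$, and $\dim\mathcal B_l\le\dim T_i$. This settles the case $m\le2$.

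Let $m\geq3$ and $\kappa=\dim_\R\K$. The subspace $N_i$ is saturated, and its leaves lie in the level sets of $v\mapsto v^*v$. These are the orbits of the unitary group of $\K^j$, which has dimension $\kappa j(j+1)/2-j$. The hypothesis gives
$$m\le\frac{9(j+1)}2-\frac9\kappa\le\frac{18j+9}{4}<5j+2,\qquad\mbox{so}\qquad m-1\le5j .$$

Let $T^l$ be the span of the images of $\mathcal B_1,\dots,\mathcal B_l$, and put $T^0=0$. Let $\psi_1,\dots,\psi_q$ be the union of bases of $\mathcal B_1,\dots,\mathcal B_{l-1}$. For $\varphi\in\mathcal B_l$, formula (\ref{block}) shows that $\psi_\alpha^*\varphi$ is an off-diagonal block of an element of $J_i$. It is therefore right multiplication by a scalar $c_\alpha(\varphi)\in\K$. This defines a real linear map $c:\mathcal B_l\to\K^q$.

The elements of $\ker c$ have their images in $T^l\cap(T^{l-1})^\perp$. Evaluation at a unit vector gives
$$\dim\ker c\le\dim T^l-\dim T^{l-1}.$$
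Next consider the map $\xi\mapsto(\psi_1^*\xi,\dots,\psi_q^*\xi)$ from $T_i$ to the $j\times q$ matrices. If $\xi$ is the image under $\varphi$ of a standard basis vector of $\K^j$, we obtain a matrix with one row equal to $c(\varphi)$ and the others zero. Hence $j\cdot{\rm rank}\,c\le\dim T_i$. For $l=1$ the map $c$ is zero. Summing over $l$,
$$\dim\mathcal A_i\le\Big(1+\frac{m-1}{j}\Big)\dim T_i\le6\dim T_i .$$
\qed

\section{The Extremal Stratum}

In this section we find the subspace $V_0$ of Theorem \ref{main}.

\begin{theorem}\label{HN}
Every foliation has a saturated subspace $V_0$ such that $\F|V_0$ satisfies (\ref{star}) and
$${\rm codim}\,V_0\le9\,(d-d(V_0)).$$
\end{theorem}

For $p\in V$ put
$$\varepsilon(p)=\dim\Sigma_p-9\,d(p).$$
Let $\varepsilon^*$ be the maximum of $\varepsilon$. Let $t$ be the smallest value of $d(p)$ on the set $\{\varepsilon=\varepsilon^*\}$, and let $S(\F)$ be the set of points with $\varepsilon(p)=\varepsilon^*$ and $d(p)=t$. This is a submanifold of dimension $k=\varepsilon^*+9t$. If $U$ is a saturated subspace and $p$ is a regular point of $\F|U$, then $\Sigma_p$ contains a neighbourhood of $p$ in $U$. Hence
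\begin{equation}\label{ineq}
\dim U-9\,d(U)\le\varepsilon^* .
\end{equation}

We shall use the theorem of Ferus \cite{F} in the following form. Let $C$ be the cone, without its vertex, over a compact connected submanifold of the unit sphere. Let $r$ be the largest codimension of the relative nullity in a tangent space of $C$. If $r>0$, then
$$\dim C\le r+\rho(r).$$
Here $\rho$ is the Radon--Hurwitz function: $\rho(2^{4a+b}c)=8a+2^b$ for $c$ odd and $0\le b\le3$. We note that
\begin{equation}\label{RH}
1\le r\le7t\quad\Longrightarrow\quad r+\rho(r)\le9t .
\end{equation}
For $t=1,2,3,4$ the largest values of $r+\rho(r)$ are $8,16,25,32$. For $5\le t\le9$ we have $r<64$, so $\rho(r)\le10\le2t$. For $t\ge10$ we have $\rho(r)\le2\log_2(7t)+2\le2t$.

\begin{lemma}\label{linear}
The closure of $S(\F)$ is a linear subspace.
\end{lemma}

\pf We use induction on $n$, and may assume that $H_0=0$. If $t=0$, then $S(\F)=\{0\}$. So let $t>0$. The origin is then not a maximum of $\varepsilon$, whence $\varepsilon^*>0$ and $k>9t$.

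Let $e\neq0$ lie in the closure of $S(\F)$. In the product neighbourhood (F1), the functions $\varepsilon$ and $d(\cdot)$ of $\F$ differ from those of $\F_e$ by constants. The latter are invariant under dilations, so they take all their values in $B$. Since $S(\F)$ meets the neighbourhood, it corresponds there to $P\times S(\F_e)$. As $\dim\nu_e<n$, the closure of $S(\F_e)$ is a linear subspace. Therefore the closure of $S(\F)$, with the origin removed, is a closed $k$-dimensional submanifold of $V\setminus\{0\}$. It contains $S(\F)$ as a dense open subset. Each component $C$ is a cone over a compact connected manifold.

Let $w\in S(\F)\cap C$. The function $\varepsilon$ of $\F_w$ has its maximum at the origin, where its value is $\dim H_w$. If $U\subset N_w$ is saturated for $\F_w$, then (\ref{ineq}), applied to $H_w\oplus U$, gives $\dim U\le9\,d(U)$. By Theorem \ref{null}, the relative nullity of $C$ has codimension at most $7t$ at $w$. By semicontinuity this holds on all of $C$. Since $k>9t$, Ferus' theorem and (\ref{RH}) show that $C$ is totally geodesic. So $W=C\cup\{0\}$ is a linear subspace. It is saturated, because the flows of vertical fields preserve $C$, and $d(W)=t$.

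Suppose that there is a second component, and let $W'$ be the corresponding subspace. Then $W\cap W'=0$, and by (\ref{sub})
$$\dim(W+W')-9\,d(W+W')\ge2k-18t=2\varepsilon^*>\varepsilon^* .$$
This contradicts (\ref{ineq}). \qed

\noindent{\bf Proof of Theorem \ref{HN}}: Let $V_0$ be the closure of $S(\F)$. It is saturated, $\dim V_0=k$, and $d(V_0)=t$. By (\ref{ineq}) we have $n-9d\le k-9t$, which is the bound on the codimension.

Let $\Sigma$ be a singular stratum of $\F|V_0$, with leaves of dimension $t'<t$, and let $p\in\Sigma$. Then $\Sigma\subset\Sigma_p$, and $\varepsilon(p)<\varepsilon^*$ by the choice of $t$. Hence $\dim\Sigma-9t'<k-9t$. The codimension of $\Sigma$ in $V_0$ thus exceeds $9(t-t')$, which is more than $2(t-t')+2$. \qed

\section{Proof of the Main Theorem}

Let $V_0$ be as in Theorem \ref{HN}, and put $t=d(V_0)$ and $V_1=V_0^\perp$. Then $\dim V_1\le9(d-t)$. We write points of $V$ as pairs $(w,v)$. If $t=0$, then $V_0\subset H_0$ splits off, and we take $\F_1=\F|V_1$ and $G$ trivial. So let $t>0$. By Theorem \ref{crit}, $\F|V_0$ is given by a group $G_0$ whose Lie algebra $\g_0$ has dimension $t$. The lemmas of Section 3 apply to $\F|V_0$, and we write $V_0^\circ$ for the set defined there.

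The field $(0,v)$ is the gradient of a basic function. By (F2) and (F3), the maps $(w,v)\mapsto(w,cv)$, $c>0$, preserve $\F$.

Let $w\in V_0^\circ$, and let $\nu^0_w$ be the normal space of its leaf in $V_0$. Then $\nu_w=\nu_w^0\oplus V_1$ and $\nu_w^0\subset H_w$. So the slice $\F_w$ is the product of the points of $\nu^0_w$ with a foliation $\F^w$ of $V_1$, of dimension $d-t$. By scaling, the tangent space of $\F^w$ at any $v$ is $\V_{(w,v)}\cap V_1$.

Given $Z\in\g_0$, choose locally a vertical field $X$ with $X(w,0)=(Zw,0)$. Conjugate it by the scalings of $V_1$ and let $c\to0$. In the limit we obtain a vertical field
\begin{equation}\label{lift}
(w,v)\mapsto(Zw,\,Y_Z(w)v),
\end{equation}
with $Y_Z(w)$ linear and smooth in $w$. It is skew, since $|v|^2$ is basic. It is determined modulo the linear fields tangent to $\F^w$. We may take it to be linear in $Z$. The fields (\ref{lift}) and the tangent spaces of $\F^w$ together span $\V_{(w,v)}$.

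We claim that $\F^w$ and the class of $Y_Z(w)$ do not change when $w$ is replaced by $w+a$, with $a\in\nu_w^0$ small. Let $(w,v)$ be regular. The field $gw\mapsto g(w+a)$, for $g\in G_0$ near the identity, is basic in $V_0$. So it is the gradient, along the plaque, of a local basic function on $V_0$. This function pulls back to a basic function near $(w,v)$. Hence $(gw,v')\mapsto(g(w+a),v')$ is a basic field along the plaque through $(w,v)$. By (F2), the map
$$(Zw,\eta)\mapsto(Z(w+a),\eta)$$
sends $\V_{(w,v)}$ onto $\V_{(w+a,v)}$. The maps $Z\mapsto Zw$ and $Z\mapsto Z(w+a)$ are injective, and the claim follows from (F3).

The flows of the fields (\ref{lift}) carry $\F^w$ to $\F^{gw}$ by linear isometries of $V_1$. Together with the claim, this shows that near any $w_0\in V_0^\circ$ we have $\F^w=h(w)\F^{w_0}$ with $h(w)\in O(V_1)$ smooth in $w$. Fix $w_0$ and put $\F_1=\F^{w_0}$. The group ${\rm Aut}(\F_1)$ of orthogonal maps permuting the leaves of $\F_1$ is closed, being the stabilizer of the closed set of normal vectors to the leaves. As $V_0^\circ$ is connected, $w\mapsto\F^w$ is a smooth map
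$$V_0^\circ\to O(V_1)/{\rm Aut}(\F_1).$$
Its derivative vanishes on each $\nu^0_w$, so it is constant by Lemma \ref{const}. Thus $\F^w=\F_1$ for all $w\in V_0^\circ$.

The same lemma now applies to the class of $Y_Z(w)$ in the quotient of $\mathfrak{so}(V_1)$ by the linear fields tangent to $\F_1$. So $Y_Z$ can be chosen constant. By (F3), $(Z,Y_Z)$ is then a linear vertical field on all of $V$.

Let $G$ be the connected group whose Lie algebra $\g$ consists of all linear vertical fields of $\F$. It preserves every leaf, and so lies in $SO(V_0)\times SO(V_1)$. It carries $\F^w$ to $\F^{gw}$, and therefore permutes the leaves of $\F_1$. The sets $G\cdot(\{w\}\times L)$ are then the leaves of a singular foliation $\F'$ with tangent spaces $\g\cdot(w,v)+T_vL$. A line which is normal to both summands at one point remains so, and thus $\F'$ is a singular Riemannian foliation. It has the same tangent spaces as $\F$ on $V_0^\circ\times V_1$, and $\F'=\F$ by (F3). Finally $\dim V_1\le9(d-t)=9\dim\F_1$. \qed

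\noindent{\bf Proof of Corollary \ref{irr}}: The subspace $V_1$ is saturated and has dimension at most $9\dim\F$. If it is zero, the leaves are the orbits of $G$. \qed

\section{A Diameter Gap}

Gorodski, Lange, Lytchak and Mendes \cite{GLLM} proved that there is a universal $\epsilon>0$ such that, for $n\geq3$ and any group $G$ of isometries of $S^{n-1}$, the diameter of $S^{n-1}/G$ is either $0$ or at least $\epsilon$. They asked whether the same holds for singular Riemannian foliations. We obtain a positive answer for small leaves.

\begin{theorem}
Let $\F$ be a singular Riemannian foliation of $S^{n-1}$ with closed leaves, where $n\ge3$ and $n>9\dim\F$. Then ${\rm diam}(S^{n-1}/\F)\ge\min\{\epsilon,\pi/2\}$.
\end{theorem}

\pf If $U$ is a saturated subspace other than $0$ and $V$, the leaves in $U$ are at distance $\pi/2$ from those in $U^\perp$. Otherwise $\F$ is homogeneous by Corollary \ref{irr}. Its leaves are closed and of dimension less than $n-1$, so the diameter is positive and the theorem of \cite{GLLM} applies. \qed

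\noindent{\bf Remark}: The constant $9$ is dictated by Theorem \ref{null} and the inequality (\ref{RH}), whereas Theorem \ref{crit} loses nothing. We do not know whether Theorem \ref{main} holds with the constant $16/7$. If it does, the Hopf fibration of $S^{15}$ is an extremal case among all singular Riemannian foliations of spheres.

\end{document}
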